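# Packing Spanning Trees of Weighted Graphs in Almost-Linear Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a randomized $m^{1+o(1)}$-time algorithm that decomposes a point of the spanning tree polytope, with a polynomially bounded common denominator, exactly into spanning trees. For graphs with polynomially bounded integer weights, this constructs a maximum spanning tree packing, a minimum forest cover, and an ideal tree packing in almost-linear time. The previous bound for these constructions was $\tilde O(n^3m)$ (Gabow and Manu 1995). The recent almost-linear algorithms either return only optimal values and edge loads, or require unit weights.

Writing out the trees can take $\Omega(mn)$ space. Our algorithm instead returns a sequence of $O(m)$ trees described by $\tilde O(m)$ edge insertions and deletions, from which any one tree can be read in $O(n+\log m)$ time.

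The same methods find a $k$-arc-connected orientation of a weighted $2k$-edge-connected graph in $m^{1+o(1)}$ time. They also show that the minimum of any submodular function on $n$ elements is certified by $O(n\log n)$ of its values.

## 1 Introduction

Let $G=(V,E)$ be a connected, loopless, undirected graph with $n$ vertices, $m$ edges, and positive integer weights $c_e$ bounded by a polynomial in $m$. A *tree packing* is a multiset of spanning trees that uses each edge $e$ at most $c_e$ times. A *forest cover* is a multiset of forests that uses each edge $e$ exactly $c_e$ times. The largest size of a packing is the *packing number*, and the smallest size of a cover is the *arboricity*. Tutte [Tut61] and Nash-Williams [NW61, NW64] gave min-max formulas for both. Thorup's *ideal tree packing* [Tho08] is a distribution over spanning trees that solves the fractional versions of both problems at once. Its marginals are the *ideal loads*.

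Computing these numbers is now well understood. Cen, Fleischmann, Li, Li, and Panigrahi [CFLLP25] computed the arboricity in $\sqrt n\,m^{1+o(1)}$ time. They also computed the cut hierarchy, which determines the ideal loads, in $nm^{1+o(1)}$ time. The directed minimum cut algorithm of Fleischmann, Li, Saranurak, and Wang [FLSW26] reduced the first bound to $m^{1+o(1)}$. Chandrasekaran and Sagar [CS26] then did the same for the second. The hierarchy says how much of each edge an optimal packing uses, but it does not supply the trees.

The trees can be found equally fast when all weights are one. After work of Arkhipov and Kolmogorov [AK24] on packing few forests, almost-linear algorithms were obtained by Gholami et al. [GHJ+26] for forest covers, and by Fleischmann, Saranurak, Wang, and Zhou [FSWZ26] for tree and arborescence packings. (The latter paper also reports concurrent work of Terao.) These algorithms treat every copy of an edge separately, so on a weighted graph their time grows with the total weight.

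For weighted graphs, the best exact bound we know in the literature is the $\tilde O(n^3m)$ bound of Gabow and Manu [GM95]. It is the reason that the ideal tree packing in [CFLLP25] takes $\tilde O(n^3m)$ time and $O(nm)$ space. If a $(1-\varepsilon)$-approximate fractional packing suffices, Chekuri and Quanrud [CQ17] find one implicitly in $\tilde O(m/\varepsilon^2)$ time.

Faster cut subroutines alone cannot close this gap. Take two paths, each with $n/2$ vertices and edges of weight $k\ge n$, and join them by $k$ edges of weight one. An optimal packing has $k=\Theta(m)$ different trees, one for each joining edge. So any algorithm that writes out its trees needs $\Omega(mn)$ time.

Short descriptions do exist. Van den Heuvel and Thomassé [HT12] proved that the forests of an optimal cover can be arranged on a circle so that each edge occupies a single interval. Their proof repeatedly shifts intervals by one position and does not give a fast algorithm.

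### 1.1 Our Results

We show that a description of nearly this size can be found in almost-linear time. Write $P(G)$ for the spanning tree polytope. An *interval representation* of edge sets $T_1,\dots,T_k$ is a list of pairs $(e,I)$, where $I\subseteq\{1,\dots,k\}$ is an interval, such that $T_i=\{e:\text{some pair }(e,I)\text{ has }i\in I\}$. The intervals of any one edge must be disjoint.

**Theorem 1.1.** *There is a Las Vegas algorithm that, given $G$, an integer $k\ge2$, and an integer vector $z\in kP(G)$, finds spanning trees $T_1,\dots,T_k$ with $\sum_i\mathbf 1_{T_i}=z$ in $m^{1+o(1)}\operatorname{polylog}k$ expected time. The output is an interval representation with $O(m\log k)$ pairs, and $T_i\ne T_{i+1}$ for at most $2m-2$ indices $i$.*

Sorting the interval endpoints turns the output into a sequence of edge insertions and deletions. For polynomially bounded $k$, a standard interval tree reports any $T_i$ in $O(n+\log m)$ time. The distinct trees and their multiplicities can also be listed in $O(mn)$ further time, which is optimal by the example above.

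The theorem gives the constructive versions of all three problems.

**Theorem 1.2.** *Each of the following can be computed with high probability in $m^{1+o(1)}$ expected time, as $O(m)$ distinct trees or forests represented by $O(m\log m)$ intervals.*

1. *A maximum tree packing. More generally, a minimum-cost packing of any feasible number of trees, for polynomially bounded integer costs.*
2. *A minimum forest cover.*
3. *An ideal tree packing, and hence optimal fractional packings and covers.*

Our flow subroutine also gives a fast version of the orientation theorem of Nash-Williams [NW60]. For unweighted graphs, Bhalgat and Hariharan [BH09] obtained $\tilde O(m+nk^4)$ time. Our bound does not depend on $k$.

**Theorem 1.3.** *Regard each edge $e$ as $c_e$ parallel copies. If $G$ is $2k$-edge-connected, then a $k$-arc-connected orientation of the copies can be found with high probability in $m^{1+o(1)}$ expected time.*

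Finally, the argument that makes our output short is not specific to graphs. The standard certificate for the minimum of a submodular function consists of $n$ greedy vertices, and so uses $\Theta(n^2)$ function values. We have not seen the following improvement stated before. It is an existence result and does not give a faster minimization algorithm.

**Theorem 1.4.** *For every submodular function $\rho$ on $n\ge2$ elements, there is a family of $O(n\log n)$ sets such that every submodular function agreeing with $\rho$ on this family has the same minimum value as $\rho$.*

### 1.2 Our Techniques

As in [FSWZ26], we split a packing of $k$ trees into two packings of about $k/2$ trees and recurse. With unit weights, each edge goes to one side, so every level of the recursion has $m$ edges. With general weights, an edge can go to both sides, and the total size can double at every level.

We therefore measure a subproblem by the dimension of the face of $P(G)$ on which it lies. The valid splits form a polytope. If we choose a *vertex* of this polytope, then the faces of the two halves share no direction, so their dimensions sum to at most the dimension of the parent. Gijswijt and Regts [GR12] used this dimension count to prove an integer Carathéodory theorem, with splits that can be very unbalanced. We apply it to balanced splits, so that dimension is conserved across only $O(\log k)$ levels.

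To turn this into a running time, we store each subproblem in space proportional to its dimension. A face of the spanning tree polytope is a product of spanning tree polytopes of minors, whose edge sets we call *atoms*. An atom with $s$ edges contributes $s-1$ to the dimension. An atom with one edge is finished, because that edge lies in all the trees of the current interval or in none. Every other atom has at most twice as many edges as dimensions. Thus each level has fewer than $2m$ unfinished edges, although the number of subproblems grows.

It remains to find a vertex split and its atoms. Here we use the method of random guide trees, introduced in [FLSW26] and extended to costs and pairs of trees in [FSWZ26]. A guide tree relaxes the spanning tree constraints to a flow problem, and the resulting flow is used to sample the next guide. In [FSWZ26], the optimum can be read off because it is a 0/1 vector. For general capacities, we show instead that the final guides lie on the same faces as the optimum. The last relaxation then has the correct unique solution, and its residual graph reveals the atoms.

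**Roadmap.** Section 3 proves the structural facts about atoms and splits. Section 4 gives the packing algorithm, assuming the flow subroutine, which is the subject of Section 5. Section 6 proves Theorems 1.2 and 1.3, and Appendix A proves Theorem 1.4.

## 2 Preliminaries

### 2.1 Basic Notation

Graphs may have parallel edges. For a graph $H$ with edge set $E$, let $E[S]$ be the set of edges with both ends in the vertex set $S$. The rank $r(F)$ of $F\subseteq E$ is the size of a maximal forest in $F$. The function $r$ is submodular.

Let $P(H)$ be the convex hull of the indicator vectors of maximal forests. Writing $x(F)=\sum_{e\in F}x_e$, we have [Edm70]
$$P(H)=\{x\in\mathbb R^E:\ x(F)\le r(F)\text{ for all }F\subseteq E,\ \ x(E)=r(E)\}.\tag{1}$$
For a flow $f$ in a digraph, $\partial f(v)$ is the inflow minus the outflow at $v$. The notation $\tilde O$ hides polylogarithmic factors.

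### 2.2 Known Results

**Fact 2.1** ([NW64], [AK24]; see also [GHJ+26]). *Suppose a graph on $n$ vertices has $L(n-1)$ edges, and $|E[S]|\le L(|S|-1)$ for all nonempty $S$. Then it splits into $L$ spanning trees, which can be found in $\operatorname{poly}(L)\,n^{1+o(1)}$ time.*

**Fact 2.2** ([EG77]). *Let $\rho$ be an integer-valued submodular function on the nodes of a digraph with integer capacities $u$. Then the polytope $\{f:0\le f\le u,\ \partial f(X)\le\rho(X)\text{ for all }X\}$ has integer vertices.*

**Fact 2.3** ([BCK+23]). *Consider a network of size $N$ with integer demands, capacities, and costs bounded by $W$ in absolute value. An integral minimum-cost flow can be found in $N^{1+o(1)}\log^2W$ time.*

**Fact 2.4** ([KP15]). *A fractional flow meeting integer demands can be randomly rounded, in near-linear expected time, to an integral flow meeting the same demands. Each arc is rounded to the floor or ceiling of its value, and its expectation is preserved.*

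## 3 Structure of Splits

### 3.1 Tight Sets and Atoms

Fix $x\in P(H)$. A set $F\subseteq E$ is *tight* if $x(F)=r(F)$. By submodularity, unions and intersections of tight sets are tight. Two edges are in the same *atom* of $x$ if every tight set contains both or neither.

Let $\varnothing=F_0\subsetneq F_1\subsetneq\dots\subsetneq F_p=E$ be a maximal chain of tight sets. Then the sets $B_j=F_j\setminus F_{j-1}$ are exactly the atoms. Indeed, if a tight set $F$ split $B_j$, we could add $F_{j-1}\cup(F\cap F_j)$ to the chain.

Define the *minor of $B_j$*, denoted $H_j$, by contracting $F_{j-1}$, keeping only the edges of $B_j$, and discarding isolated vertices. Its rank function is $r_j(X)=r(F_{j-1}\cup X)-r(F_{j-1})$. Given the chain, one pass with a union-find structure builds all these minors.

**Lemma 3.1.** *The following hold.*

*(a) $x|_{B_j}\in P(H_j)$. If we choose a maximal forest in each $H_j$, their union is a maximal forest of $H$.*

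*(b) If $B_j=\{e\}$, then $x_e\in\{0,1\}$. If $|B_j|\ge2$, then $H_j$ is connected and loopless, and $0<x_e<1$ for all $e\in B_j$.*

*(c) If $d\in\mathbb R^E$ has $d(B_j)=0$ for all $j$, then $x\pm\eta d\in P(H)$ for all sufficiently small $\eta>0$.*

*Proof.* For $X\subseteq B_j$, we have $x(X)=x(F_{j-1}\cup X)-r(F_{j-1})\le r_j(X)$, with equality for $X=B_j$. This proves the first claim of (a). The second follows by induction on $j$, since a maximal forest of $H_j$ extends any maximal forest of $F_{j-1}$ to one of $F_j$.

If $B_j=\{e\}$, then $x_e=r_j(\{e\})\in\{0,1\}$. Otherwise, maximality of the chain gives $x(X)<r_j(X)$ whenever $\varnothing\ne X\subsetneq B_j$. Taking $X=\{e\}$ shows that $e$ is not a loop and that $x_e<1$. Taking $X=B_j\setminus\{e\}$ shows that $x_e>0$. If $H_j$ were disconnected, the edges of one component and the remaining edges would have ranks summing to $x(B_j)$. This contradicts the strict inequalities, and (b) follows.

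For (c), every tight set is a union of atoms. So moving along $d$ changes no constraint of (1) that holds with equality. ∎

### 3.2 Vertex Splits Conserve Dimension

Let $z\in kP(H)$, and let $k=k'+k''$ with $k',k''\ge1$. The *split polytope* is
$$\mathcal S=\{y:\ y\in k'P(H),\ \ z-y\in k''P(H)\}.$$
It contains $(k'/k)z$, so it is nonempty.

**Lemma 3.2.** *Let $y$ be a vertex of $\mathcal S$. Let $\mathcal A'$ and $\mathcal A''$ be the sets of atoms of $y/k'$ and $(z-y)/k''$. Then*
$$\sum_{B\in\mathcal A'}(|B|-1)+\sum_{B\in\mathcal A''}(|B|-1)\le|E|-1.$$
*If some edge $e$ has $y_e=z_e=k'$, then the bound improves to $|E|-2$.*

*Proof.* Let $D'$ be the space of vectors that sum to zero on every atom of $\mathcal A'$, and define $D''$ likewise. The two sums in the statement are $\dim D'$ and $\dim D''$.

If $d\in D'\cap D''$, then $y\pm\eta d\in\mathcal S$ for small $\eta$ by Lemma 3.1(c). Since $y$ is a vertex, $d=0$. Both spaces lie in the hyperplane $d(E)=0$, which proves the first bound.

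If $y_e=z_e=k'$, then $\{e\}$ is tight for $y/k'$, and $E\setminus\{e\}$ is tight for $(z-y)/k''$. Thus $\{e\}$ is an atom of both points. Both spaces then also satisfy $d_e=0$. This is an independent equation, because $z_e<k$ forces $|E|\ge2$. ∎

The second case is the split used in [GR12]. It is available for every edge with $0<z_e<k$.

**Fact 3.3.** *If $k'=z_e$ and $0<z_e<k$, then the maximum of $y_e$ over $\mathcal S$ is $z_e$.*

*Proof.* Every $y\in\mathcal S$ has $y\le z$. Write $z$ as a nonnegative combination of maximal forests with total coefficient $k$. The forests containing $e$ have total coefficient $k'$. Their part of the combination is a point $y\in\mathcal S$ with $y_e=z_e$. ∎

## 4 Tree Packing Algorithm

### 4.1 Tree-Constrained Flows

We find splits by solving the following problem. An instance has:

- a digraph with node set $U$, integer capacities $u$, integer costs $w$, and integer demands $b\in\mathbb Z^U$;
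- connected loopless graphs $H_1,\dots,H_q$, whose edge sets $E_1,\dots,E_q$ are disjoint subsets of $U$;
- positive integer multipliers $k_1,\dots,k_q$.

A flow $0\le f\le u$ is *feasible* if $\partial f(v)=b(v)$ at every node outside $\bigcup_iE_i$, and
$$x_i(f):=\frac{(\partial f-b)|_{E_i}}{k_i}\in P(H_i)\qquad\text{for all }i.$$

Let $Q$ be the polytope of feasible flows. If $Q$ is nonempty, it is the polytope of Fact 2.2 for
$$\rho(X)=b(X)+\sum_ik_i\,r_{H_i}(X\cap E_i),$$
which then satisfies $\rho(U)=0$. Hence **$Q$ has integer vertices**.

We prove the next lemma in Section 5.

**Lemma 4.1 (Solve-Flow).** *Consider a feasible instance with $N$ nodes and arcs in total, whose numbers are bounded by $W$ in absolute value. For any $\delta\in(0,1/2)$, Algorithm 2 runs in $N^{1+o(1)}\operatorname{polylog}(W/\delta)$ expected time. With probability at least $1-\delta$, it returns a minimum-cost vertex $f$ of $Q$, together with a maximal chain of tight sets for each $x_i(f)$.*

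The split polytope is a special case. Take two copies $H'$ and $H''$ of $H$, with multipliers $k'$ and $k''$. For each edge $e$, add an arc $e''\to e'$ of capacity $z_e$, and set $b(e')=0$ and $b(e'')=-z_e$. The feasible flows are exactly the vectors $y\in\mathcal S$.

Many splits can be computed in one call by taking the disjoint union of their instances. This is valid because a vertex of a product of polytopes is a vertex in each factor.

### 4.2 Algorithm Framework

A *task* is a triple $(H,z,I)$. Here $H$ is connected and loopless with at least two edges, $I$ is an interval of at least two integers, and $z\in|I|\,P(H)$ is integral. The task asks for one spanning tree of $H$ for each index in $I$, such that each edge $e$ is used $z_e$ times.

We alternate two kinds of steps. *Halving steps* keep the recursion shallow. *Pivot steps* serve only to keep the number of distinct trees linear.

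> **Algorithm 1: Pack-Trees$(G,z,k)$**
>
> Begin with the task $(G,z,\{1,\dots,k\})$. In rounds $1,2,\dots$, process all current tasks $(H,z,I)$ together.
>
> 1. In an odd round (halving), set $k'=\lfloor|I|/2\rfloor$ and use zero costs. In an even round (pivot), choose any edge $e$ of $H$, set $k'=z_e$, and use the objective of maximizing $y_e$. Set $k''=|I|-k'$.
> 2. With one call to Solve-Flow, find an optimal vertex $y$ of every split polytope, and the chains of both halves.
> 3. Let $I'$ be the first $k'$ indices of $I$, and let $I''$ be the rest. For each $(a,J)\in\{(y,I'),(z-y,I'')\}$ and each atom $B$ of $a/|J|$:
>    - if $B=\{e\}$ and $a_e=|J|$, output $(e,J)$;
>    - if $|B|\ge2$, create the task (minor of $B$, $a|_B$, $J$) for the next round.

*Proof of Theorem 1.1.* The case $m=1$ is trivial. Assume first that every call to Solve-Flow succeeds.

**Correctness.** Each $y$ is integral. By Lemma 3.1(b), every new task $(H,z,I)$ has a connected loopless graph and satisfies $0<z_e<|I|$ on all its edges. In particular $|I|\ge2$, and pivot steps are well defined.

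A halving step reduces the interval length to at most $\lceil|I|/2\rceil$, and a pivot step does not increase it. So no tasks remain after $2\lceil\log_2k\rceil$ rounds.

We now use induction from the last round to the first. For each index of $J$, the pairs output for the atoms of $a/|J|$ and their descendants give a maximal forest in each minor. By Lemma 3.1(a), these combine into a spanning tree of $H$. Each edge $e$ is used $y_e$ times in $I'$ and $z_e-y_e$ times in $I''$, as required.

**Size of a round.** Give the task $(H,z,I)$ the potential $|E(H)|-1$. By Lemma 3.2, the tasks created by one step have total potential at most that of their parent. Hence the total potential in every round is at most $m-1$.

Every task has at least two edges, so the tasks of a round have at most $2m-2$ edges in total. Each round therefore makes one call of size $O(m)$ and outputs fewer than $4m$ pairs.

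**Number of trees.** Each step introduces one boundary, between $I'$ and $I''$. The tree $T_i$ can change only at such a boundary, so it suffices to count steps.

Call a step *lossy* if its children have smaller total potential than their parent. There are at most $m-1$ lossy steps. Every pivot step is lossy, by Fact 3.3 and Lemma 3.2. A halving step that is not lossy creates at least one task, which undergoes a pivot step in the next round. So there are at most $m-1$ such halving steps, and at most $2m-2$ steps in all.

**Running time.** Choose $\delta=1/(8\lceil\log_2k\rceil)$. All calls then succeed with probability at least $3/4$. Up to and including the first failed call, the expected time is at most $m^{1+o(1)}\operatorname{polylog}k$.

Stop an attempt if it exceeds four times this bound. Check the size bounds, disjointness, and edge multiplicities of the output directly. Check that every $T_i$ is a spanning tree by passing the insertions and deletions to a dynamic connectivity structure [HLT01]. These checks take $\tilde O(m\log k)$ time. Each attempt succeeds with probability at least $1/2$, and we repeat until one does. ∎

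## 5 The Solve-Flow Subroutine

This section proves Lemma 4.1. The scheme of random costs, relaxed flows, and resampled guide trees follows [FLSW26, FSWZ26]. A network that supports the resampling step already appears in [FSWZ26, Lemma 4.3]. We give a full construction because we also need its behavior on tight sets.

### 5.1 The Guide Network

Let $T$ be a spanning tree of a connected loopless graph $H$ with $n$ vertices. Take a centroid decomposition of $T$, and let $C_h$ be the subtree in which $h$ is chosen as centroid. The subtrees at any one level are disjoint, and at most $\log_2n$ levels have subtrees with two or more vertices.

For $v\in C_h\setminus\{h\}$, let $\pi_h(v)$ be the neighbor of $v$ towards $h$. For an edge $e$ of $H$, let $h(e)$ be the first centroid chosen on the $T$-path between its ends, counting the ends themselves. This path lies in $C_{h(e)}$.

The network $\mathcal N(H,T)$ has a node for each $e\in E$, a node $(h,v)$ for each $h$ and each $v\in C_h\setminus\{h\}$, and a *sink* for each edge of $T$. Its arcs are:

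- $e\to(h(e),v)$ for each end $v\ne h(e)$ of $e$, with infinite capacity;
- $(h,v)\to$ the sink of the tree edge $v\,\pi_h(v)$, with infinite capacity;
- $(h,v)\to(h,\pi_h(v))$ when $\pi_h(v)\ne h$, with capacity one.

The network is acyclic and has size $O(|E|+n\log n)$. A node $e$ can reach only sinks of edges on its $T$-path.

A *routing* of $x\ge0$ is a flow in which each node $e$ supplies $x_e$ and each sink absorbs exactly one unit. Let $R(H,T)$ be the set of vectors that have a routing. All of them satisfy $x(E)=n-1$.

We say that $T$ *respects* $F\subseteq E$ if $|T\cap F|=r(F)$. In that case, the $T$-path of every edge of $F$ lies in $T\cap F$.

**Lemma 5.1.** *The following hold.*

*(a) Suppose no infinite arc leaves the node set $Z$. If $Z$ contains $s$ sinks and $a$ unit arcs leave it, then $r(E\cap Z)\le s+a$. Consequently, $P(H)\subseteq R(H,T)$.*

*(b) If $x\in R(H,T)$ and $T$ respects $F$, then $x(F)\le r(F)$.*

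*(c) If $x\in R(H,T)$ and $L\ge4\log_2n$, then every nonempty vertex set $S$ satisfies*
$$\bigl(x+(L-1)\mathbf 1_T\bigr)(E[S])\le L(|S|-1).$$

*Proof.* (a) Form a graph $K$ on the vertices of $H$. It contains the $s$ tree edges whose sinks lie in $Z$. It also contains an edge $vh$ for each unit arc $(h,v)\to(h,\pi_h(v))$ leaving $Z$.

We claim that $v$ is connected to $h$ in $K$ whenever $(h,v)\in Z$. The tree edge $v\,\pi_h(v)$ is in $K$, so the claim holds if $\pi_h(v)=h$. Otherwise, either $(h,\pi_h(v))\in Z$ and we use induction, or $K$ contains $vh$.

It follows that both ends of each $e\in E\cap Z$ are connected to $h(e)$ in $K$. Thus $r(E\cap Z)\le s+a$. For $x\in P(H)$, we get $x(E\cap Z)-s\le a$. This is the cut condition for the existence of a routing.

(b) All flow from $F$ is absorbed by the $r(F)$ sinks of $T\cap F$.

(c) Let $T[S]$ have $\kappa$ components, so that it has $|S|-\kappa$ edges. Call $h$ *relevant* if $h=h(e)$ for some $e\in E[S]$. Call $(h,v)$ an *exit* if $h$ is relevant, $v\in S$, and $\pi_h(v)\notin S$.

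Every flow path from $E[S]$ either ends at a sink of $T[S]$ or visits an exit. An exit carries at most two units, one to its sink and one along its unit arc. So it remains to count exits.

For relevant $h$, let $\kappa_h$ be the number of components of $T[S\cap C_h]$. Each component not containing $h$ gives one exit. If $\kappa_h=1$, that component contains the $T$-path of an edge $e$ with $h(e)=h$. It therefore contains $h$, and there is no exit. In all cases, $h$ has at most $2(\kappa_h-1)$ exits.

Fix a level with $p$ relevant centroids, and let $Y$ be the union of the vertex sets of their subtrees. These subtrees and $T[S]$ together form a forest on $S\cup Y$. Counting its edges gives
$$(|S|-\kappa)+(|Y|-p)-\Bigl(|S\cap Y|-\sum_h\kappa_h\Bigr)\le|S\cup Y|-1.$$
This rearranges to $\sum_h(\kappa_h-1)\le\kappa-1$.

Summing over levels, there are at most $2(\kappa-1)\log_2n$ exits. Hence
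$$x(E[S])\le|S|-\kappa+L(\kappa-1).$$
Adding $(L-1)(|S|-\kappa)$ proves (c). ∎

**Lemma 5.2 (Resample).** *Given a routing of $x\in R(H,T)$ and an integer $L\ge4\log_2n$, we can sample a spanning tree $T'$ with*
$$\mathbb E[\mathbf 1_{T'}]=(1-1/L)\mathbf 1_T+x/L$$
*in $\operatorname{poly}(L)\,|E|^{1+o(1)}$ expected time.*

*Proof.* Add a source that sends $x_e$ to each node $e$. All demands are now integers, so Fact 2.4 applies. It gives an integral $\hat x\in R(H,T)$ with $\mathbb E[\hat x]=x$.

By Lemma 5.1(c) and Fact 2.1, the graph with multiplicities $\hat x+(L-1)\mathbf 1_T$ splits into $L$ spanning trees. Return one of them uniformly at random. ∎

We say that $T$ *respects $x\in P(H)$* if it respects every tight set of $x$. It suffices to check one maximal chain. If $T$ respects the chain, then $|T\cap B|=x(B)$ for every atom $B$, and every tight set is a union of atoms.

**Lemma 5.3.** *Suppose $T$ respects $x\in P(H)$. Given a routing of $x$, we can find a maximal chain of tight sets in time linear in the size of $\mathcal N(H,T)$.*

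*Proof.* Call a node set *closed* if no arc of the residual graph leaves it. We show that the tight sets are exactly the sets $E\cap Z$ with $Z$ closed.

If $Z$ is closed, then its outgoing arcs are saturated and its incoming arcs are empty. In the notation of Lemma 5.1(a), $x(E\cap Z)=s+a\ge r(E\cap Z)$. So $E\cap Z$ is tight.

Conversely, let $F$ be tight, and let $Z$ be the set of nodes reachable from $F$ in $\mathcal N(H,T)$. Then $E\cap Z=F$, and no arc leaves $Z$. Since $T$ respects $F$, the set $Z$ contains at most $r(F)=x(F)$ sinks. Flow conservation forces all arcs entering $Z$ to be empty. Hence $Z$ is closed.

Now order the strongly connected components of the residual graph so that every prefix is closed. Intersect the prefixes with $E$ and remove repetitions. This gives a chain of tight sets. It is maximal, because no closed set splits a component. ∎

### 5.2 The Algorithm

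Given guide trees $T_1,\dots,T_q$, the *relaxed instance* replaces each condition $x_i(f)\in P(H_i)$ by $x_i(f)\in R(H_i,T_i)$.

To solve it, attach $\mathcal N(H_i,T_i)$ to the nodes $E_i$, with zero costs and with capacities and sink demands multiplied by $k_i$. Infinite capacities can be replaced by $k_iN$. The result is an ordinary minimum-cost flow problem of size $O(N\log N)$, and its solution includes a routing of every $x_i(f)$. By Lemma 5.1(a), the relaxed instance admits every flow in $Q$.

Set $L=4\lceil\log_2(N+1)\rceil$ and $M=\lceil2NW/\delta\rceil$. Let $\tau=\Theta(L\log(NW/\delta))$, with a sufficiently large constant.

> **Algorithm 2: Solve-Flow**
>
> 1. Replace each cost $w_a$ by $2NWM\,w_a+\xi_a$, where the $\xi_a$ are independent and uniform in $\{1,\dots,M\}$.
> 2. Choose arbitrary spanning trees $T_i^0$ of the graphs $H_i$.
> 3. For $t=1,\dots,\tau$: find a minimum-cost flow $f^t$ in the relaxed instance with guides $T_i^{t-1}$. For each $i$, obtain $T_i^t$ from $T_i^{t-1}$ and $x_i(f^t)$ by Lemma 5.2.
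> 4. Solve the relaxed instance with guides $T_i^\tau$. Return its solution and the chains given by Lemma 5.3.

We begin the analysis with a standard isolation argument [MVV87, KS01].

**Lemma 5.4.** *With probability at least $1-\delta/2$, the new costs have a unique minimizer $f^*$ over $Q$. This minimizer is a vertex and is optimal for the original costs.*

*Proof.* Fix all perturbations except $\xi_a$. The optimum is a concave piecewise linear function of $\xi_a$, with integer slopes between $0$ and $W$. It therefore has at most $W$ breakpoints.

If two optimal flows differ on $a$, then $\xi_a$ is a breakpoint. A union bound over arcs bounds the probability of non-uniqueness by $NW/M\le\delta/2$.

The perturbation contributes between $0$ and $NWM$ to the cost of any flow. So it cannot reverse the order of two integral flows whose original costs differ. ∎

From now on, fix new costs for which Lemma 5.4 holds, and let $\mathrm{OPT}$ be the cost of $f^*$.

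**Lemma 5.5.** *With probability at least $1-\delta/2$, the tree $T_i^\tau$ respects $x_i(f^*)$ for every $i$.*

*Proof.* Let $\theta=(1-1/L)^\tau$. Define
$$\bar f=\theta f^*+\sum_{t=1}^{\tau}\frac1L\Bigl(1-\frac1L\Bigr)^{\tau-t}\mathbb E[f^t],\qquad y_i=\mathbb E[\mathbf 1_{T_i^\tau}]\in P(H_i).$$
The coefficients in $\bar f$ sum to one. Thus $\bar f$ meets the capacities and fixed demands, and its cost is at most $\mathrm{OPT}$. Iterating Lemma 5.2 gives
$$y_i-x_i(\bar f)=\theta\bigl(\mathbf 1_{T_i^0}-x_i(f^*)\bigr).\tag{2}$$
The entries of this vector sum to zero and have absolute value at most $\theta$.

For the analysis only, add a node of demand zero. Join it in both directions to every node of $\bigcup_iE_i$, using arcs of capacity one and cost zero. Let $Q^+$ be the feasible polytope of the enlarged instance.

Our choice of $\tau$ ensures $W\theta\le1$. By (2), we can extend $\bar f$ to a flow $g\in Q^+$ with $x_i(g)=y_i$, using at most $NW\theta$ total flow on the new arcs.

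Since $Q^+$ has integer vertices, $g$ is the expectation of a random integral flow $\phi\in Q^+$. Define:

- $\beta$, the probability that $\phi$ uses a new arc, so that $\beta\le NW\theta$;
- $\gamma$, the probability that $\phi$ uses no new arc but differs from $f^*$;
- $\Delta=\operatorname{poly}(NW/\delta)$, a bound on the absolute cost of any flow within the capacities.

In the event counted by $\gamma$, the flow $\phi$ costs at least $\mathrm{OPT}+1$. Therefore
$$\mathrm{OPT}\ge\mathbb E[\operatorname{cost}(\phi)]\ge\mathrm{OPT}+\gamma-2\Delta\beta.$$
It follows that $\Pr[\phi\ne f^*]\le\varepsilon:=(2\Delta+1)NW\theta$.

Let $F$ be tight for $x_i(f^*)$. Then
$$\mathbb E\bigl[r(F)-|T_i^\tau\cap F|\bigr]=r(F)-y_i(F)=\mathbb E\bigl[r(F)-x_i(\phi)(F)\bigr]\le\varepsilon N.$$
The random variable on the left is a nonnegative integer. So $T_i^\tau$ fails to respect $F$ with probability at most $\varepsilon N$.

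Fix one maximal chain for each $i$. Together these chains have at most $N$ nonempty sets. The total failure probability is thus at most $\varepsilon N^2$, which is at most $\delta/2$ by our choice of $\tau$. ∎

*Proof of Lemma 4.1.* Suppose the conclusions of Lemmas 5.4 and 5.5 hold. Let $f\ne f^*$ be feasible for the last relaxed instance.

By Lemma 5.1(b), $f$ satisfies every constraint of $Q$ that holds with equality at $f^*$. Hence $f^*+\eta(f-f^*)\in Q$ for small $\eta>0$. Since $f^*$ is the unique optimum of $Q$, the flow $f$ costs strictly more than $f^*$.

Step 4 therefore returns $f^*$, and Lemma 5.3 returns the required chains. The algorithm performs $\tau+1$ minimum-cost flow computations and $\tau$ rounds of resampling. Facts 2.1, 2.3, and 2.4 give the stated time. ∎

## 6 Arboricity, Ideal Tree Packing, and Orientation

### 6.1 Packings and Covers

We recall the cut hierarchy from [CFLLP25]. The *ratio* of a vertex partition with $s\ge2$ parts is the weight of its crossing edges divided by $s-1$. The hierarchy recursively divides $G$ along the finest partition of minimum ratio.

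For an internal node $p$, let $G_p$ be the subgraph induced by its vertex set, with each child contracted. Let $G_p$ have $n_p$ vertices and edge set $E_p$, and set $\sigma_p=c(E_p)/(n_p-1)$. We use the following known facts [Tho08, CFLLP25, CS26].

- The sets $E_p$ partition $E$. A union of spanning trees, one from each $G_p$, is a spanning tree of $G$.
- The partition of $G_p$ into singletons has minimum ratio. The ideal load of $e\in E_p$ is $\ell(e)=c_e/\sigma_p$.
- The values $\min_p\sigma_p$ and $\max_p\sigma_p$ are the fractional packing number and the fractional arboricity. The floor of the first is the packing number, and the ceiling of the second is the arboricity.
- The hierarchy can be computed with high probability in $m^{1+o(1)}$ expected time [CS26, Theorem 1.1].

*Proof of Theorem 1.2.* Compute the hierarchy. We use Lemma 4.1 with $\delta=1/\operatorname{poly}(m)$. Decompositions with $k\le1$ are trivial.

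**Packing.** Let $k$ be the packing number, or the requested number of trees. Use the single graph $H_1=G$ with multiplier $k$, and add a node $s$ with $b(s)=-k(n-1)$. For each edge $e$, set $b(e)=0$ and add an arc $s\to e$ with capacity $c_e$ and the cost of $e$.

Every packing of $k$ trees gives a feasible flow of the same cost. Lemma 4.1 returns a cheapest integral $z\in kP(G)$ with $z\le c$. Decompose it by Theorem 1.1.

**Cover.** Let $k$ be the arboricity. Use the same network with capacities $k$, demands $b(e)=-c_e$, and $b(s)=c(E)-k(n-1)$. Extending the forests of an optimal cover to spanning trees shows that this instance is feasible.

We obtain an integral $z\in kP(G)$ with $z\ge c$. Decompose $z$, and keep only the first $c_e$ indices assigned to each edge $e$. The trees become forests, and each edge introduces at most one new boundary.

**Ideal packing.** For a nonempty proper vertex set $S$ of $G_p$, consider the partition into $S$ and singletons. Its ratio is at least $\sigma_p$, so
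$$c(E_p)-c(E_p[S])\ge\sigma_p(n_p-|S|).$$
This gives $c(E_p[S])\le\sigma_p(|S|-1)$. Summing over the components of any edge set verifies (1), so $\ell|_{E_p}\in P(G_p)$.

Apply Theorem 1.1 to $G_p$ with $k_p=c(E_p)$ and $z=(n_p-1)\,c|_{E_p}$. Identify index $i$ with the real interval $[(i-1)/k_p,\,i/k_p)$. For $t\in[0,1)$, let $T(t)$ be the union of the trees assigned to $t$ in all the graphs $G_p$.

Then $T(t)$ is a spanning tree, and for uniform $t$ it contains $e$ with probability exactly $\ell(e)$. Since the sets $E_p$ partition $E$, the total time and output size are as claimed.

Finally, scaling this distribution by $\min_p\sigma_p$ gives an optimal fractional packing. Scaling it by $\max_p\sigma_p$ and trimming excess intervals gives an optimal fractional cover. ∎

### 6.2 Orientations

*Proof of Theorem 1.3.* Fix a root $v_0$. Let $\deg(v)$ be the weighted degree of $v$. Let $\chi(v)=1$ for $v\ne v_0$, and $\chi(v_0)=0$.

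Build an instance with two copies of $G$, both with multiplier $k$, and with one further node for each vertex $v$. For $i=1,2$, the node $e^i$ has demand $-c_e$ and has arcs of capacity $c_e$ to the two ends of $e$. The node $v$ has demand $\deg(v)-2k\chi(v)$.

This instance is feasible. A $k$-arc-connected orientation exists by [NW60]. By Edmonds' theorem [Edm73], it contains $k$ disjoint out-arborescences rooted at $v_0$. For every copy of $e$ outside them, send one unit from $e^1$ to the head of that copy. Do the same from $e^2$, using $k$ disjoint in-arborescences and tails. Each vertex $v$ receives exactly $\deg(v)-2k\chi(v)$.

Find an integral feasible flow by Lemma 4.1. Let $a_i(v)$ be the flow that $v$ receives from copy $i$. Let $z^i\in kP(G)$ be such that $e^i$ sends out $c_e-z_e^i$. Define
$$p_i(v)=a_i(v)+k\chi(v).$$
Then $p_1+p_2=\deg$ and $p_1(V)=c(E)$. For nonempty $S$ with $v_0\notin S$,
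$$p_i(S)\ge(c-z^i)(E[S])+k|S|\ge c(E[S])+k.\tag{3}$$

If instead $v_0\in S\ne V$, apply (3) to $p_2$ and $\bar S=V\setminus S$. This gives
$$p_1(S)=c(E)-\deg(\bar S)+p_2(\bar S)\ge c(E)-\deg(\bar S)+c(E[\bar S])+k=c(E[S])+k.$$

Thus $p_1(S)\ge c(E[S])$ for all $S$, with equality at $V$. This is Hall's condition for assigning each edge copy to one of its ends so that each $v$ receives $p_1(v)$ copies. One more flow computation finds the assignment.

Orient each copy towards its assigned end. Every nonempty proper set $S$ then has $p_1(S)-c(E[S])\ge k$ entering arcs. ∎

## 7 Closing Remarks

Exact tree packings and forest covers of weighted graphs can now be constructed in the same almost-linear time as their optimal values. Three questions remain.

First, our argument does not handle weighted *arborescence* packing. The in-degree equations would add a third family of constraints to each split, and the split would no longer be a tree-constrained flow. Second, our algorithm is randomized, and we do not give a deterministic counterpart. Third, we use $O(\log k)$ intervals per edge on average, whereas one circular interval per edge is possible by [HT12]. It would be interesting to construct that representation equally fast.

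## Appendix A: Short Certificates for Submodular Minimization (Proof of Theorem 1.4)

Subtract a constant so that $\rho(\varnothing)=0$, and let $V$ be the ground set. Define the base polytope $B(\rho)$ by (1), with $\rho$ in place of $r$. Tight sets, atoms, and Lemma 3.1(c) carry over unchanged. For a maximal chain $(F_j)$, the minors are
$$\rho_j(X)=\rho(F_{j-1}\cup X)-\rho(F_{j-1}).$$

A point $x$ for which the chain is tight restricts to a point of each $B(\rho_j)$. Conversely, for any chain, combining one point from each $B(\rho_j)$ gives a point of $B(\rho)$. Indeed, submodularity gives
$$\rho_j\bigl(X\cap(F_j\setminus F_{j-1})\bigr)\le\rho(X\cap F_j)-\rho(X\cap F_{j-1}),$$
and the right-hand sides telescope.

A family of sets *certifies* $x\in B(\rho)$ if $x\in B(\rho')$ for every submodular $\rho'$ that agrees with $\rho$ on the family and on $\varnothing$ and $V$. Let $s(D)$ be the worst-case size of a smallest certifying family when $|V|=D+1$. Clearly $s(0)=0$ and $s(1)\le2$.

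We use a theorem of Dobbins [Dob15]: every point of a $2d$-dimensional polytope is the midpoint of two points on faces of dimension at most $d$. The statement extends to polytopes of smaller dimension by taking a product with a cube and projecting.

For $D\ge2$, write $x=(x'+x'')/2$, with $x'$ and $x''$ on faces of dimension at most $\lceil D/2\rceil$. By Lemma 3.1(c), the atoms of each of these points satisfy $\sum_B(|B|-1)\le\lceil D/2\rceil$.

To certify $x'$, include its maximal chain, and recursively certify its restriction to each minor. A set $X$ used for $\rho_j$ is recorded as $F_{j-1}\cup X$. Do the same for $x''$. By convexity, the union of the two families certifies $x$. Hence
$$s(D)\le2D+2\max\Bigl\{\sum_js(D_j):\ \sum_jD_j\le\lceil D/2\rceil\Bigr\}.$$

Let $\alpha_i=\max_{1\le D\le2^i}s(D)/D$. The recurrence gives $\alpha_i\le2+(1+2^{1-i})\alpha_{i-1}$. The product of the factors $1+2^{1-i}$ is bounded, so $\alpha_i=O(i+1)$. Thus $s(n-1)=O(n\log n)$.

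Finally, Edmonds [Edm70] showed that some $x\in B(\rho)$ satisfies $\sum_v\min(x_v,0)=\min\rho$. Take a family certifying this $x$, and add $\varnothing$, $V$, and a minimizer of $\rho$. Any submodular $\rho'$ agreeing with $\rho$ on these sets has $\rho'(X)\ge x(X)\ge\min\rho$ for all $X$, with equality at that minimizer. ∎
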